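\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\tg}{\widetilde\gamma}

\begin{document}

\title[A Borg-Levinson theorem for variable coefficients]{A Borg-Levinson theorem for higher order elliptic operators with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that spectral data on any open part of the boundary determine a compact manifold and a self-adjoint elliptic operator of arbitrary order on it, up to a diffeomorphism and a gauge transformation. The principal symbols are assumed strictly convex, and one of the two operators compared is assumed to have a unique continuation property, which holds generically. Finitely many of the data may be missing.
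\end{abstract}

\maketitle

\section{Introduction}

Borg \cite{Bo} and Levinson \cite{Le} showed that a Sturm-Liouville potential is determined by its spectrum together with a second sequence of spectral data. For the Schr\"odinger operator on a bounded domain, Nachman, Sylvester and Uhlmann \cite{NSU} and Novikov \cite{No} proved that the Dirichlet eigenvalues and the Neumann traces of the eigenfunctions determine the potential. Isozaki \cite{Is} found that finitely many of these data can be discarded.

For second order operators the problem, known in this generality as Gel'fand's inverse problem, has a complete answer. By the theorem of Belishev and Kurylev \cite{BK}, based on the boundary control method and on Tataru's unique continuation theorem \cite{Ta}, the data determine the manifold and the Riemannian metric. The lower order terms are determined up to gauge, and local and incomplete data suffice, see \cite{KK,KKL}.

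Krupchyk and P\"aiv\"arinta \cite{KP} extended the Borg-Levinson theorem to operators $P(D)+q$ of higher order, where $P(D)$ is known and has constant coefficients. Later work on the spectral problem \cite{LYZ,AB} and on the problem at a fixed frequency \cite{KLU,BG} concerns lower order perturbations of the polyharmonic operator. The recently announced solution of the smooth anisotropic Calder\'on problem \cite{OA} concerns second order operators. It is natural to ask whether the theorem of Belishev and Kurylev holds in every order, that is, whether the data determine the whole operator, including its principal part. For an anisotropic thin plate, the principal part is the quantity of main interest.

There are two obstacles. The evolution equations associated with a higher order operator have infinite speed of propagation, so the domains of influence used in the boundary control method are not available. Moreover, the principal symbol is in general not a power of a quadratic form, so the operator cannot be reduced to Laplacians.

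In this paper we answer the question for operators with strictly convex principal symbols, for which the underlying geometry is a Finsler metric. No condition is imposed on the topology, the shape of the boundary, trapped rays or conjugate points. Unique continuation can fail for smooth elliptic operators of higher order \cite{Pl}, and we assume a qualitative form of it for one of the two operators. We verify this assumption for a dense $G_\delta$ set of operators in every order and dimension, for all analytic operators, and for all operators with simple characteristics on surfaces. As an application, we determine the shape, the density and the six stiffness coefficients of an anisotropic plate. To our knowledge, these are the first global uniqueness results of this kind for smooth scalar operators with an unknown non-Riemannian principal symbol.

Section 2 contains the statements. In Section 3 we prove a theorem of Holmgren type, which replaces both finite speed of propagation and Tataru's theorem. The main result is proved in Section 4, applications are given in Section 5, and Section 6 deals with incomplete data.

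\section{Statement of results}

Let $M$ be a compact connected smooth manifold of dimension $n\ge2$ with non-empty boundary and interior $M^\circ$. We regard $M$ as a domain in a closed manifold $\widetilde M$ with a smooth positive density. Let $P$ be a formally self-adjoint scalar differential operator of order $d=2m$, $m\ge1$, with smooth coefficients near $M$, whose principal symbol $p(x,\xi)$ is positive for $\xi\ne0$. Fix a vector field $\p_\nu$ transversal to $\p M$, and set
\[
\gamma u=(u,\dots,\p_\nu^{m-1}u)|_{\p M},\qquad
\tg u=(\p_\nu^mu,\dots,\p_\nu^{2m-1}u)|_{\p M}.
\]
On $\mathcal D(P)=\{u\in H^{2m}(M):\gamma u=0\}$ the operator $P$ is self-adjoint, with eigenvalues $\lambda_1\le\lambda_2\le\dots$ and an orthonormal basis of eigenfunctions $\varphi_k\in C^\infty(M)$.

A smooth function $u$ on an open set $V$ is called \emph{$P$-analytic} if for each compact $K\subset V$ there is $C$ such that
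\[
\|P^lu\|_{L^2(K)}\le C^{l+1}(dl)!,\qquad l=0,1,\dots.
\]
Local solutions of $Pu=\lambda u$ are examples. We shall use two assumptions.
\begin{itemize}
\item[\textbf{(A1)}] The Hessian $\p_\xi^2p(x,\xi)$ is positive definite for all $x$ and all $\xi\neq0$.
\item[\textbf{(A2)}] In some neighborhood of $M$, every $P$-analytic function on a connected open set which vanishes on a non-empty open subset vanishes identically.
\end{itemize}

Consider two such pairs $(M_j,P_j)$, $j=1,2$, of the same dimension and order, with eigenvalues $\lambda_{k,j}$. Suppose that a non-empty open subset $\Gamma$ of $\p M_1$ is identified, by a diffeomorphism, with an open subset of $\p M_2$.

\begin{thm}\label{main}
Assume that $P_1$ and $P_2$ satisfy \emph{(A1)} and that $P_1$ satisfies \emph{(A2)}. Assume that, for some orthonormal bases of eigenfunctions $\varphi_{k,j}$,
\begin{equation}\label{data}
\lambda_{k,1}=\lambda_{k,2},\qquad \tg\varphi_{k,1}=\tg\varphi_{k,2}\quad\text{on }\Gamma,
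\end{equation}
for all $k\ge1$. Then there are a diffeomorphism $\Psi:M_1\to M_2$, equal to the identity on $\Gamma$, and a nowhere vanishing $a\in C^\infty(M_1)$, such that the operator $Wf=a\,(f\circ\Psi)$ is unitary from $L^2(M_2)$ onto $L^2(M_1)$, and
\[
P_1W=WP_2,\qquad \tg Wf=\tg f\quad\text{on }\Gamma,\quad f\in\mathcal D(P_2).
\]
\end{thm}

Conversely, every such $W$ preserves the data, so the conclusion is optimal. No agreement of the coefficients or of the densities on $\Gamma$ is assumed.

\begin{thm}\label{incomplete}
Theorem \emph{\ref{main}} remains valid if \eqref{data} is assumed only for $k>N$, where $N$ is arbitrary.
\end{thm}

The next result describes the scope of (A2).

\begin{thm}\label{classes}
The assumption \emph{(A2)} holds in each of the following cases.
\begin{itemize}
\item[(i)] The coefficients of $P$ are real analytic.
\item[(ii)] $P$ belongs to a certain dense $G_\delta$ subset, in the $C^\infty$ topology, of the set of formally self-adjoint operators of order $2m$ on $\widetilde M$ satisfying \emph{(A1)}.
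\item[(iii)] $n=2$, and for each $x\in M$ the binary form $p(x,\cdot)$ has no repeated complex linear factor.
\end{itemize}
\end{thm}

Thus each of these operators, if it satisfies (A1), is determined among \emph{all} smooth operators of the same order satisfying (A1), on all manifolds. For $m=1$ both assumptions are automatic, and we recover the results of \cite{BK,KK}. We do not know whether (A1) or (A2) can be removed. Since our coefficients are smooth, the results of \cite{KP} on bounded potentials are not contained in ours.

We shall study the kernel $\sum_k\varphi_{k,1}(x)\overline{\varphi_{k,2}(y)}$, which solves an equation of ultrahyperbolic type. The use of such kernels goes back to Gel'fand and Levitan \cite{GL} and, in several dimensions, to Berezanskii \cite{Be}. The new ingredient is the following local result, which does not require (A2).

\begin{thm}\label{holmgren}
Let $P_1(x,D_x)$ and $P_2(y,D_y)$ be formally self-adjoint operators of order $d$ with smooth coefficients near $0\in\R^n$, satisfying \emph{(A1)}. Let $\phi$ be a smooth real function near $0\in\R^{2n}$ with $\phi(0)=0$ and $\phi'(0)=\eta=(\eta_1,\eta_2)$, where
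\[
p_1(0,\eta_1)\ne p_2(0,\eta_2).
\]
If a distribution $w$ satisfies $P_1w=P_2w$ and $\supp w\subset\{\phi\le0\}$ near $0$, then there are a neighborhood $\mathcal N$ of $0$ and a constant $C$ such that
\begin{equation}\label{analytic}
\|P_1^lw\|_{L^2(\mathcal N)}\le C^{l+1}(dl)!,\qquad l=0,1,\dots.
\end{equation}
\end{thm}

\section{Proof of Theorem \ref{holmgren}}

We first describe the argument. Functions of $P_1+P_2$ commute with the equation, however irregular the coefficients are from the analytic point of view. We apply such a function to $w$ and multiply by an exponential weight. If the result decays exponentially, we obtain \eqref{analytic}. If it does not, we obtain states which are so concentrated that the uncertainty principle forces certain Poisson brackets to vanish, and (A1) then gives $p_1(0,\eta_1)=p_2(0,\eta_2)$.

The combination of a weight with a frequency filter comes from \cite{Ro,Ta,H2,RZ}, and the identity for $F_{tt}$ below is that of logarithmic convexity \cite{AN}. The argument is modelled on Kashiwara's watermelon theorem for the analytic wave front set, see \cite[Section 9.6]{H1}. For G\aa rding's inequality and semiclassical measures we refer to \cite{Zw}.

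Write $X=(x,y)$, with dual variable $\Xi$. Subtracting $|X|^2$ from $\phi$, we may assume that $\phi\le-|X|^2$ on $\supp w$. We regard a neighborhood of $0$ as a subset of $\mathbb T^n\times\mathbb T^n$ and extend $\phi$ smoothly. We extend each $P_j$ to a self-adjoint operator on $\mathbb T^n$ with positive principal symbol. Adding a common constant, which does not affect \eqref{analytic}, we may assume that $P_j\ge0$. Let $v=\chi w$, where $\chi$ has small support and equals $1$ near $0$, and put
\[
L=\tfrac12(P_1+P_2),\qquad Q=P_1-P_2 .
\]
These operators commute, and $L$ is elliptic. Their principal symbols are denoted by $\ell$ and $q$. We have $L^lv=P_1^lw$ near $0$, and $\phi\le-\delta<0$ on $\supp Qv$. We may assume that $v\ne0$.

Let $\psi$ be a non-constant polynomial with negative leading coefficient, let $g$ be smooth and real, and let $h>0$ be small. The semiclassical principal symbol of $e^{g/h}\psi(h^dL)e^{-g/h}$ is $\psi(\ell(X,\Xi+ig'))$. If its real part is everywhere less than $b$, G\aa rding's inequality gives
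\begin{equation}\label{energy}
\|e^{g/h}e^{t\psi(h^dL)/h}f\|\le e^{bt/h}\|e^{g/h}f\|,\qquad t\ge0,
\end{equation}
in the $L^2$ norm. The same energy estimate in the semiclassical Sobolev spaces $H^s_h$ gives parabolic smoothing. Hence, for any fixed distribution $f$,
\begin{equation}\label{upper}
h\log\|e^{g/h}e^{t\psi(h^dL)/h}f\|\le\max_{\supp f}g+bt+o(1),\qquad h\to0,
\end{equation}
uniformly for $t$ in compact subsets of $(0,\infty)$ and $g$ in bounded subsets of $C^\infty$.

Fix real polynomials $\alpha,\beta$ such that $\deg\beta>\deg\alpha\ge1$ and the leading coefficient of $\beta$ is positive. For small $\e>0$ let
\[
\psi=-i\alpha-\e\beta,\qquad G_\e(X,\Xi)=\e^{-1}\Re\psi(\ell(X,\Xi+i\e\phi')).
\]
This is a polynomial in $(\e,\Xi)$. Its part of highest degree $D=d\deg\beta$ in $\Xi$ is negative definite and independent of $\e$, and
\[
G_0=\alpha'(\ell)\,\phi'\cdot\p_\Xi\ell-\beta(\ell).
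\]
We set $\mu=\min_{\{\ell=1\}}G_0-1$ and
\[
u(\sigma,t)=e^{\e\sigma\phi/h}e^{t\psi(h^dL)/h}v,\qquad F(\sigma,t)=h\log\|u(\sigma,t)\|.
\]

\begin{prop}\label{decay}
Let $\e$ be sufficiently small. If for some $t>0$ we have $F(1,t)\le\e\mu t$ for all small $h$, then \eqref{analytic} holds.
\end{prop}

\begin{proof}
Take an even integer $J>\deg\beta$, and then $K>0$ so large that $-K(\ell-1)^J-G_0<-\mu-1/2$ everywhere. Let $\psi_z(\lambda)=-\e K(\lambda-1)^J+z\lambda$. If $\e$, and then $z\in\C$, are small, we have
\[
\Re(\psi_z-\psi)(\ell(X,\Xi+i\e\phi'))<-\e(\mu+1/2).
\]
By \eqref{energy} for the polynomial $\psi_z-\psi$ and by the hypothesis,
\[
\|e^{\e\phi/h}e^{t\psi_z(h^dL)/h}v\|\le e^{-\e t/(2h)}.
\]
Let $\mathcal N$ be a small neighborhood of $0$ on which $\phi>-t/4$. Put $b=\e Kt$ and $E_h=\exp(-b(h^dL-1)^J/h)$. Cauchy's inequalities in $z$ give, for some $c>0$,
\begin{equation}\label{band}
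\|(h^dL)^lE_hv\|_{L^2(\mathcal N)}\le l!\,(h/c)^le^{-c/h},\qquad l\ge0.
\end{equation}

Let $\Theta(r)=c_J\int_r^\infty e^{-s^J}ds$, normalized by $\Theta(-\infty)=1$, and let
\[
\Pi_h=\Theta\big((b/h)^{1/J}(h^dL-1)\big).
\]
Then $\Pi_hv\to v$ as distributions when $h\to0$, and $\p_h\Pi_h=h^{-1-1/J}(c_1h^dL+c_2)E_h$ with constants $c_1,c_2$. For large $l$ we write
\[
L^lv=L^l\Pi_{1/l}v-\int_0^{1/l}L^l\p_h\Pi_hv\,dh.
\]
By \eqref{band}, the norm of the integral in $L^2(\mathcal N)$ is at most
\[
C^{l+1}\int_0^1h^{-dl-2}e^{-c/h}dh\le C_1^{l+1}(dl)!.
\]
For the first term, write $v=(1+L)^sv_0$ with $s\ge0$ and $v_0\in L^2$. Since $\Theta(r)\le Ce^{-r^J}$ for $r\ge0$, the spectral theorem bounds its norm by
\[
\|v_0\|\,l^{d(l+s)}\sup_{\lambda\ge0}\,(1+\lambda)^{l+s}\,\Theta\big((bl)^{1/J}(\lambda-1)\big)\le C^{l+1}(dl)!.
\]
This proves \eqref{analytic} for large $l$. The remaining values follow by elliptic regularity, after shrinking $\mathcal N$.
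\end{proof}

\begin{prop}\label{critical}
If \eqref{analytic} fails in every neighborhood of $0$, then there is $\Xi\in\R^{2n}$ such that
\[
G_0(0,\Xi)\ge\mu,\qquad \eta\cdot\p_\Xi G_0(0,\Xi)=0,\qquad q(0,\Xi+s\eta)=O(s^4),\quad s\to0.
\]
\end{prop}

\begin{proof}
Fix a small $\e$. We introduce another small parameter $\theta$. Constants are independent of $\theta$ and $h$, and $h$ is small depending on $\theta$.

\emph{Step 1. Choice of the states.} By \eqref{upper}, there is $B$ such that $F(\sigma,t)\le Bt$ for $1/2\le\sigma\le3/2$, for $t$ in any given compact subset of $(0,\infty)$, and for small $h$. Take $R>0$ with $B-R^2<\e\mu$, let $t_0=\theta e^{-R/\theta}$, and consider
\[
F(\sigma,t)/t-\theta^{-1/2}(\sigma-1)^2-\theta^2\log^2(t/t_0)
\]
on the rectangle $|\sigma-1|\le R\theta^{1/4}$, $|\log(t/t_0)|\le R/\theta$. Here $t\le\theta$. On the boundary this function is less than $\e\mu$. By Proposition \ref{decay}, it exceeds $\e\mu$ at $(1,t_0)$ along a sequence $h\to0$. For these $h$ it has an interior maximum $(\sigma,t)$, at which
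\begin{equation}\label{max}
\e\mu\le F/t\le B,\quad F_t=F/t+O(\theta),\quad F_{\sigma\sigma}\le2\theta^{-1/2}t,\quad F_{tt}\le C\theta/t.
\end{equation}
Let $\hat u=u(\sigma,t)/\|u(\sigma,t)\|$, and write $\langle T\rangle=(T\hat u,\hat u)$.

\emph{Step 2. Concentration.} Put
\[
A=e^{\e\sigma\phi/h}\psi(h^dL)e^{-\e\sigma\phi/h},\qquad S=\tfrac12(A+A^*),
\]
and $Y_0=S-\langle S\rangle$, $Z=\e\phi-\langle\e\phi\rangle$. Since $h\p_\sigma u=\e\phi u$ and $h\p_tu=Au$, we have
\[
F_t=\langle S\rangle,\qquad hF_{\sigma\sigma}=2\|Z\hat u\|^2,\qquad hF_{tt}=2\|Y_0\hat u\|^2+\tfrac12\langle[A^*,A]\rangle.
\]
The operator $S$ is elliptic of order $D$ at large frequencies, and $\langle S\rangle$ is bounded. Therefore
\[
|\langle[A^*,A]\rangle|\le Ch\|\hat u\|^2_{H^D_h}\le C'h(1+\|Y_0\hat u\|^2).
\]
From \eqref{max} and $t\le\theta$ we obtain
\begin{equation}\label{variance}
\|Z\hat u\|^2\le h\theta^{-1/2}t,\qquad \|Y_0\hat u\|^2\le Ch\theta/t,\qquad\|\hat u\|_{H_h^D}\le C.
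\end{equation}

Next write $T=e^{\e\sigma\phi/h}h^dQe^{-\e\sigma\phi/h}=Y_1+iY_2$, with $Y_1,Y_2$ symmetric. As $Q$ commutes with $L$, we can apply \eqref{upper} to $Qv$. Together with $F\ge\e\mu t$, this gives $\|T\hat u\|\le e^{-c/h}$ when $\theta$ is small. Since $\langle[T^*,T]\rangle=O(h)$, it follows that $\|Y_1\hat u\|^2+\|Y_2\hat u\|^2\le Ch$. Thus
\begin{equation}\label{product}
\|Y_k\hat u\|\,\|Z\hat u\|\le Ch\theta^{1/4},\qquad k=0,1,2.
\end{equation}

Finally, let $g\ge0$ be a smooth function, vanishing only at $0$, with $g\le\e|X|^2/2$ on $\supp v$. By \eqref{upper} for the weight $\e\sigma\phi+g$, we have $\|e^{g/h}\hat u\|\le e^{C\theta/h}$.

\emph{Step 3. The uncertainty principle.} Pass to a subsequence $h\to0$ along which $\sigma$, $t$ and $\langle S\rangle$ converge and $\hat u$ has a semiclassical measure $\mathfrak m$. By \eqref{variance}, this is a probability measure. Let $y_k$ be the limiting principal symbol of $Y_k$. By Step 2, $\mathfrak m$ is supported in the set
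\[
y_0=y_1=y_2=0,\qquad g\le C\theta,
\]
which is bounded uniformly in $\theta$. Let $\mathcal B$ be a semiclassical quantization of a compactly supported smooth symbol $b$, $|b|\le1$. For $Y=Y_k$,
\[
\langle\mathcal B[Y,Z]\rangle=(\mathcal BZ\hat u,Y\hat u)-(\mathcal BY\hat u,Z\hat u)+\langle[\mathcal B,Y]Z\rangle-\langle[\mathcal B,Z]Y\rangle.
\]
For fixed $\theta$ the last two terms are $O(h^{3/2})$. Dividing by $h$, using \eqref{product}, letting $h\to0$ and taking the supremum over $b$, we get
\[
\int\sum_{k=0}^2|\phi'\cdot\p_\Xi y_k|\,d\mathfrak m\le C\theta^{1/4}.
\]
Choose a point of $\supp\mathfrak m$ at which the integrand is at most $C\theta^{1/4}$. As $\theta\to0$ we have $\sigma\to1$, and a subsequence of these points converges to a point $(0,\Xi_\e)$. It satisfies
\[
G_\e(0,\Xi_\e)\ge\mu,\qquad\eta\cdot\p_\Xi G_\e(0,\Xi_\e)=0,
\]
and the real polynomial $s\mapsto q(0,\Xi_\e+s\eta)$ vanishes together with its derivative at $s=i\e$. This polynomial is therefore divisible by $(s^2+\e^2)^2$. The inequality $G_\e\ge\mu$ keeps $\Xi_\e$ bounded as $\e\to0$, and any limit point has the required properties.
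\end{proof}

We now finish the proof of Theorem \ref{holmgren}. Suppose that \eqref{analytic} fails. Let $B_0=\sup_{\Xi\neq0}|\phi'\cdot\p_\Xi\ell^{1/d}|$. For small $\kappa>0$ put
\[
\alpha_0(\lambda)=\lambda^{1/d},\qquad\beta_0(\lambda)=\kappa^2\log^2\lambda,\qquad I=[\lambda_-,\lambda_+]=\{\beta_0\le2B_0+4\}.
\]
Modify these functions on $[0,\lambda_-)$ so that they become smooth on $[0,\infty)$, with $|\alpha_0'|\le(\lambda^{1/d})'$ and $\beta_0\ge2B_0+4$ on that interval. Approximate them in $C^2([0,3\lambda_+])$ by polynomials $\alpha,\beta$, and add to $\beta$ a sufficiently high power of $\lambda/(2\lambda_+)$. The resulting polynomials are as close as we wish to $\alpha_0,\beta_0$ in $C^2(I)$. They satisfy $\mu\ge-B_0-2$, while $G_0\le-B_0-3$ where $\ell\notin I$.

Hence the point given by Proposition \ref{critical} satisfies $\ell(0,\Xi)\in I$. Passing to the limit in the approximation, we obtain a point $\Xi=(\xi_1,\xi_2)$ with the same properties for $\alpha_0,\beta_0$. Put $\omega_j=p_j(0,\cdot)^{1/d}$ and $r(s)=\ell(0,\Xi+s\eta)^{1/d}$. These properties say that
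\[
\omega_j(\xi_j+s\eta_j)=r(s)+O(s^4),\qquad j=1,2,
\]
and that $r'-\kappa^2d^2\log^2r$ has a critical point at $s=0$. Since $|r'(0)|\le B_0$ and $r(0)^d\in I$, we get
\[
r(0)r''(0)=2\kappa^2d^2r'(0)\log r(0)=O(\kappa).
\]
Let $\zeta_j$ be the limits of $\xi_j/r(0)$ along a sequence $\kappa\to0$. By homogeneity,
\[
\omega_j(\zeta_j)=1,\qquad\omega_j''(\zeta_j)\eta_j\cdot\eta_j=0,\qquad\omega_1'(\zeta_1)\cdot\eta_1=\omega_2'(\zeta_2)\cdot\eta_2.
\]
By (A1), the Hessian $\omega_j''(\zeta_j)$ is non-negative with kernel $\R\zeta_j$. So $\eta_j=c_j\zeta_j$, and Euler's identity gives $c_1=c_2$. Then $p_1(0,\eta_1)=c_1^d=p_2(0,\eta_2)$, contrary to the hypothesis. \qed

\section{Proof of Theorem \ref{main}}

Define $W:L^2(M_2)\to L^2(M_1)$ by $W\varphi_{k,2}=\varphi_{k,1}$. We shall use only the following properties of $W$:
\begin{equation}\label{W}
\begin{gathered}
\|W\|\le1,\qquad WP_2\subset P_1W,\qquad W^*P_1\subset P_2W^*,\\
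\tg Wf=\tg f,\quad\tg W^*g=\tg g\quad\text{on }\Gamma,\qquad f\in\mathcal D(P_2),\ g\in\mathcal D(P_1).
\end{gathered}
\end{equation}
We first prove a local result, which confines the kernel of $W$ to the graph of a diffeomorphism. We apply it at $\Gamma$, and then at the boundary of the largest set on which $W$ has the desired form. The use of distance-like functions as coordinates is borrowed from the boundary control method \cite{KKL}.

Let $V\subset\R^n$ be a ball centered at $0$, and put
\[
V_\pm=V\cap\{\pm x_n>0\},\qquad\Sigma=V\cap\{x_n=0\},\qquad\Delta=\{(x,x):x\in\Sigma\}.
\]
In local coordinates we always multiply functions by the square root of the density, so that the operators are symmetric for the Lebesgue measure.

\begin{prop}\label{local}
Let $P_1,P_2$ be formally self-adjoint on $V$ and satisfy \emph{(A1)}, and let $P_1$ satisfy \emph{(A2)} on $V$. Let $W_+$ be a bounded operator on $L^2(V_+)$. Assume that the kernel $w$ of its extension by zero to $L^2(V)$ satisfies
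\begin{equation}\label{ultra}
P_1(x,D_x)w=P_2^t(y,D_y)w\quad\text{in }(V\times V)\setminus\Delta.
\end{equation}
Then there are neighborhoods $V_1,V_2$ of $0$ and a diffeomorphism $\Psi:V_1\to V_2$, fixing the points of $\Sigma$ and preserving its sides, such that the compression $T:L^2(V_2\cap V_+)\to L^2(V_1\cap V_+)$ of $W_+$ has the form $Tf=a\,(f\circ\Psi)$. Here $a$ is smooth in $V_1\cap V_+$, and $T^*T=\varrho I$ with a constant $\varrho$.
\end{prop}

\begin{proof}
Let $\mathcal S=\supp w\subset\{x_n\ge0,\ y_n\ge0\}$. Suppose that a smooth real function $\phi$, restricted to $\mathcal S$, has a local maximum at $(x_0,y_0)\in\mathcal S\setminus\Delta$, and that $\phi_x'\ne0$ there. We claim that
\begin{equation}\label{char}
p_1(x_0,\phi'_x)=p_2(y_0,\phi'_y).
\end{equation}
Otherwise Theorem \ref{holmgren}, applied to $P_1$ and $P_2^t$, gives \eqref{analytic} on a product $B_1\times B_2$ of small balls centered at $x_0$ and $y_0$. Since $\phi_x'\ne0$, after shrinking $B_2$ we have $w=0$ on $O\times B_2$ for some non-empty open $O\subset B_1$. For $f\in C_0^\infty(B_2)$, the function $\int w(\cdot,y)f(y)dy$ is $P_1$-analytic on $B_1$ and vanishes on $O$. By (A2), $w=0$ on $B_1\times B_2$, a contradiction.

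Next we show that
\begin{equation}\label{edge}
\mathcal S\cap\big((\Sigma\times V)\cup(V\times\Sigma)\big)\subset\Delta.
\end{equation}
For $\Sigma\times V$, use \eqref{char} with $\phi=-x_n$. Let $y_0\in\Sigma$. Theorem \ref{holmgren} with $\phi=-y_n$ gives \eqref{analytic} near each point $(x,y_0)$ with $x\ne y_0$. As $n\ge2$, any such $x$ lies in a connected open set $O\Subset V\setminus\{y_0\}$ which meets $V_-$. By compactness, \eqref{analytic} holds on $O\times B_2$ for some ball $B_2$ about $y_0$. Since $w=0$ for $x\in V_-$, (A2) gives $w=0$ on $O\times B_2$. This proves \eqref{edge}.

Write $x=(x',x_n)$. For small $\vartheta\in\R^{n-1}$, solve the eikonal equations
\[
p_j(x,d\phi_j^\vartheta)=1,\qquad\phi_j^\vartheta(x',0)=|x'|^2+\vartheta\cdot x',\qquad\p_{x_n}\phi_j^\vartheta>0,
\]
near a fixed closed ball $K$ centered at $0$. On $K\cap\{x_n\ge0\}$ the function $\phi^0_j$ is positive except at $0$. By \eqref{edge} and compactness, there is $\delta>0$ such that, for all small $\vartheta$,
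\[
\min(\phi_1^\vartheta(x),\phi_2^\vartheta(y))>\delta\quad\text{on }\mathcal S\cap\p(K\times K).
\]
For $\tau>0$ let $b(s)=s+\tau/(\delta-s)$, $s<\delta$, and consider
\[
\phi(x,y)=\phi_2^\vartheta(y)-b(\phi_1^\vartheta(x))\quad\text{on }\mathcal S\cap(K\times K)\cap\{\phi_1^\vartheta(x)<\delta\}.
\]
If $\phi$ is positive somewhere, it attains its maximum in the interior of $K\times K$. The maximum point is not in $\Delta$, where $\phi<0$. But $p_1(x,\phi_x')=(b')^d>1=p_2(y,\phi_y')$, which contradicts \eqref{char}. Letting $\tau\to0$, we get $\phi_2^\vartheta(y)\le\phi_1^\vartheta(x)$ on $\mathcal S$ near $0$. The function $\phi_1^\vartheta(x)-b(\phi_2^\vartheta(y))$ gives the opposite inequality in the same way.

Let $\vartheta$ run through $0$ and a basis of $\R^{n-1}$ consisting of small vectors. The corresponding $n$ functions $\phi_j^\vartheta$ form a coordinate system $F_j$ at $0$. Near $0$, the set $\mathcal S$ is thus contained in the graph of
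\begin{equation}\label{Psi}
\Psi=F_2^{-1}\circ F_1,
\end{equation}
which fixes the points of $\Sigma$ and preserves its sides. Let $V_2$ be a small ball about $0$ and $V_1=\Psi^{-1}(V_2)$.

A bounded operator on $L^2$ with kernel supported on the diagonal is a multiplication operator. Hence $Tf=a\,(f\circ\Psi)$ with $a\in L^\infty$. By \eqref{ultra}, $P_1T=TP_2$ on $C_0^\infty(V_2\cap V_+)$. Taking $f=1$ locally, we get an elliptic equation for $a$, so $a$ is smooth. The operator $T^*T$ is multiplication by a smooth real function $\varrho$, and it commutes with $P_2$. Thus $\p_\xi p_2\cdot d\varrho=0$ for all $\xi$. Taking $\xi=d\varrho$, we see that $\varrho$ is constant.
\end{proof}

We call $x\in M_1^\circ$ \emph{regular} if there are a neighborhood $U$ of $x$, a diffeomorphism $\Psi$ of $U$ onto an open subset of $M_2^\circ$, and a smooth function $a$, such that $W$ maps $L^2(\Psi(U))$ unitarily onto $L^2(U)$ by $f\mapsto a\,(f\circ\Psi)$. Since $W$ is a contraction, we then have
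\begin{equation}\label{regular}
Wf=a\,(f\circ\Psi),\qquad g=a\,\big((W^*g)\circ\Psi\big)\qquad\text{on }U,
\end{equation}
for all $f\in L^2(M_2)$ and $g\in L^2(M_1)$. In particular, $a$ and $\Psi$ are unique, and are defined on the whole open set $\mathcal U$ of regular points. The function $|a|^2$ is the Jacobian of $\Psi$ with respect to the two densities. Notice also that if a compression of $W$ to $L^2(\Psi(U))\to L^2(U)$ is unitary, then it coincides with $W$ on $L^2(\Psi(U))$.

\begin{prop}\label{start}
All interior points sufficiently close to a given point of $\Gamma$ are regular, and $\Psi$ is given there by \eqref{Psi}.
\end{prop}

\begin{proof}
Choose boundary coordinates on the two manifolds which agree on $\Gamma$, with $M_j^\circ$ given by $V_+$ and $\Sigma\subset\Gamma$. Let $W_+$ be the compression of $W$ to $L^2(V_+)$. We verify \eqref{ultra}. For $g\in C_0^\infty(V)$ and $u\in\mathcal D(P_j)$, Green's formula reads
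\[
(P_jg,u)-(g,P_ju)=b_j(g,\tg u),
\]
where $b_j$ involves $\tg u$ only near $\Sigma\cap\supp g$. Let $W_t=We^{-tP_2}=e^{-tP_1}W$. For $f,g\in C_0^\infty(V)$, \eqref{W} gives
\[
(P_1g,W_tf)-(g,W_tP_2f)=b_1(g,\tg e^{-tP_2}f)-\overline{b_2(f,\tg e^{-tP_1}g)}.
\]
The kernel of $e^{-tP_j}$ and all its derivatives are $O(t^\infty)$ as $t\to0$, locally uniformly off the diagonal and up to the boundary \cite{Gr}. If $\supp g\times\supp f$ does not meet $\Delta$, the right hand side therefore tends to zero. This is \eqref{ultra}.

Let $T$ be given by Proposition \ref{local}. It remains to show that $\varrho=1$. Take $f\in\mathcal D(P_2)$ supported close to $0$, with $\tg f\ne0$. Then $Tf=\chi Wf$, where $\chi\in C_0^\infty(V_1)$ equals $1$ near $\supp Tf$. Hence $Tf\in\mathcal D(P_1)$ and $\tg Tf=\tg f$. The same argument for $T^*$ gives $\varrho\,\tg f=\tg T^*Tf=\tg f$.
\end{proof}

\begin{prop}\label{all}
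Every point of $M_1^\circ$ is regular.
\end{prop}

\begin{proof}
Define a Riemannian metric on $M_j$ by letting $|v|^2$, $v\in T_xM_j$, be the average of $(\xi\cdot v)^2$ over $\{\xi:p_j(x,\xi)\le1\}$, as in \cite{MT}. Extend it to $\widetilde M_j$. By \eqref{W} and \eqref{regular}, the map $\Psi$ preserves the principal symbols, so it is a local isometry on $\mathcal U$.

Suppose that $\mathcal U\ne M_1^\circ$. Take $z\in\mathcal U$ close to a point of $\p\mathcal U\cap M_1^\circ$, and let $B$ be the largest open geodesic ball in $\mathcal U$ centered at $z$. We may assume that $\overline B\subset M_1^\circ$ and that the radius of $B$ is smaller than both injectivity radii. There is a point $x_0\in\p B\setminus\mathcal U$. On $B$ we have $\Psi=\exp_{\Psi(z)}\circ\, d\Psi_z\circ\exp_z^{-1}$. This formula extends $\Psi|_B$ to a diffeomorphism $\Psi_0$ of a neighborhood of $\overline B$ into $\widetilde M_2$, and $y_0=\Psi_0(x_0)\in M_2$.

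Eigenfunction expansions of functions in $C_0^\infty(M_1^\circ)$ converge uniformly, so some eigenfunction $g$ of $P_1$ satisfies $g(x_0)\ne0$. The function $W^*g$ is smooth and vanishes on $\p M_2$, and $|a|$ is bounded on $B$. By \eqref{regular}, $W^*g(y_0)\ne0$. Thus $y_0\in M_2^\circ$, and $a|_B$ has a smooth non-vanishing extension near $x_0$.

Choose coordinates at $x_0$ in which $B$ is given by $V_-$, and transport them to $M_2$ by $\Psi_0$. After conjugating $P_2$ by a smooth function of modulus one, $W$ becomes the identity on $L^2(V_-)$. So $P_1=P_2$ on $V_-$, and the compression of $W$ to $L^2(V)$ has the form $I\oplus W_+$. Its kernel solves the equation in \eqref{ultra} on $V\times V$, and the kernel of $I\oplus0$ solves it outside $\Delta$. Proposition \ref{local} therefore applies to $W_+$.

Extend the resulting $a$ and $\Psi$ to $V_-$ by $1$ and by the identity. Then $Wf=a\,(f\circ\Psi)$ near $0$ for all $f$ supported near $0$. By \eqref{W}, $W$ maps test functions to smooth functions. Taking $f=1,y_1,\dots,y_n$ near $0$, we see that $a$ and $\Psi$ are smooth across $\Sigma$. The function $|a|^2/|\det\Psi'|$ equals $1$ on one side of $\Sigma$ and $\varrho$ on the other, so $\varrho=1$. Hence $x_0$ is regular, a contradiction.
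\end{proof}

The same continuation argument, with $B$ chosen in $M_2^\circ$ and Proposition \ref{local} still applied to $W_+$, shows that all points of $M_2^\circ$ are regular for $W^*$. Thus $\Psi:M_1^\circ\to M_2^\circ$ is a diffeomorphism, and $Wf=a\,(f\circ\Psi)$ is unitary. As a Riemannian isometry of the interiors, $\Psi$ extends to a diffeomorphism $M_1\to M_2$, which fixes $\Gamma$ by Proposition \ref{start}. Finally, the terms of order $d-1$ in $P_1W=WP_2$ show that $\p_\xi p_1\cdot da/a$ is smooth up to the boundary. The vectors $\p_\xi p_1$ span the tangent space, so $da/a$ is smooth on $M_1$, and $a$ extends smoothly without zeros. Theorem \ref{main} is proved.

\section{Applications}

We first prove Theorem \ref{classes}. If $u$ is $P$-analytic near $x_0$, then the series
\begin{equation}\label{lift}
U(t,x)=\sum_{l\ge0}\frac{(it)^{dl}}{(dl)!}(-P)^lu(x)
\end{equation}
converges near $(0,x_0)$ to a solution of the elliptic equation $(D_t^d+P)U=0$. We have $U(0,\cdot)=u$, and $U$ vanishes over every open set on which $u$ vanishes.

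\subsection{Analytic and generic operators}
If the coefficients of $P$ are analytic, then $U$ is analytic, and (i) follows. In particular, any constant coefficient operator satisfying (A1) on a Euclidean domain is determined among operators with arbitrary smooth coefficients satisfying (A1).

For (ii), give $\widetilde M$ a real analytic structure. After conjugation by a positive function we may assume that the density is analytic. The set $\mathcal P$ of operators in (ii) is open in a Fr\'echet space, so it is a Baire space. Approximating the coefficients and symmetrizing, we see that analytic operators are dense in $\mathcal P$.

Fix a countable base of coordinate balls. For balls $B',B''\Subset B$ from this base and an integer $C$, let $\mathcal E$ be the set of $P\in\mathcal P$ for which there is $u\in C^\infty(B)$ with
\[
u|_{B'}=0,\qquad\|u\|_{L^2(B'')}\ge1,\qquad\|P^lu\|_{L^2(B)}\le C^{l+1}(dl)!,\quad l\ge0.
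\]
If a sequence in $\mathcal E$ converges in $\mathcal P$, interior elliptic estimates give a subsequence of the corresponding functions which converges in $C^\infty(B)$. The three conditions pass to the limit, so $\mathcal E$ is closed. By (i), it contains no analytic operator, so it is nowhere dense. Every operator violating (A2) lies in one of these countably many sets. This proves (ii).

\subsection{Operators on surfaces}
We use the following case of the theorem of Tataru, Robbiano--Zuily and H\"ormander \cite{Ta,RZ,H2}, see also \cite[Section 1.2]{LL}. Consider an elliptic operator on $\R_t\times\R_x^n$ with smooth coefficients independent of $t$ and real principal symbol $r(x,\tau,\xi)$. Unique continuation holds across a hypersurface with conormal $(0,\eta)$ at $(t_0,x_0)$ if, for every real $\xi$, the polynomial $z\mapsto r(x_0,0,\xi+z\eta)$ has no multiple non-real zero.

In case (iii), this condition holds for $D_t^d+P$, for every $\eta\ne0$ and every $x_0$ near $M$. If (A2) failed, there would be a $P$-analytic function $u$ vanishing in a disc whose boundary meets $\supp u$. The theorem, applied to \eqref{lift} and the cylinder over the disc, excludes this. The proof of Theorem \ref{classes} is complete.

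\subsection{Anisotropic plates}
Let $\Omega\subset\R^2$ be a bounded connected smooth domain. The vibrations of a clamped thin plate are described by the operator
\[
Pu=\rho^{-1}\sum_{i,j,k,l}\p_i\p_j(C^{ijkl}\p_k\p_lu)\quad\text{in }L^2(\Omega,\rho\,dx),
\]
where $\rho>0$ and $C^{ijkl}=C^{jikl}=C^{klij}$ are real and smooth on $\overline\Omega$. For an orthotropic material we have $\rho p=D_1\xi_1^4+2H\xi_1^2\xi_2^2+D_2\xi_2^4$ in the material axes, which may vary from point to point. In this case (A1) means $0<H<3\sqrt{D_1D_2}$, and (iii) then means $H\ne\sqrt{D_1D_2}$.

\begin{cor}
Let two plates $(\Omega_j,\rho_j,C_j)$ satisfy \emph{(A1)}, and let the first satisfy condition \emph{(iii)} of Theorem \emph{\ref{classes}}. Assume that they coincide in a neighborhood of a boundary arc $\Gamma$, and that \eqref{data} holds for all large $k$, with the Euclidean normal derivatives. Then $\Omega_1=\Omega_2$, $\rho_1=\rho_2$ and $C_1=C_2$.
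\end{cor}

\begin{proof}
Apply Theorem \ref{incomplete}. By \eqref{Psi}, $\Psi$ is the identity near $\Gamma$. There $a$ commutes with $P_1$, so it is constant, and $a=1$ because $W$ preserves the traces. For any affine function $r$, the function $a\,(r\circ\Psi)-r$ is annihilated by $P_1$ and vanishes near $\Gamma$. By (A2) it vanishes identically. Hence $a=1$ and $\Psi$ is the identity. It follows that $\Omega_1=\Omega_2$ and $P_1=P_2$, and unitarity gives $\rho_1=\rho_2$.

The quadratic form $C_1-C_2$ on symmetric $2\times2$ matrices vanishes on all $\xi\otimes\xi$, so it equals $2e(x)\det$ for a smooth function $e$. The equality $P_1=P_2$ now reads
\[
e_{22}u_{11}-2e_{12}u_{12}+e_{11}u_{22}=0\quad\text{for all }u,
\]
where subscripts denote derivatives. Thus $e$ is affine. It vanishes near $\Gamma$, so $e=0$.
\end{proof}

\section{The case of incomplete spectral data}

To prove Theorem \ref{incomplete}, it suffices to construct an operator satisfying \eqref{W}. For $x,y\in\Gamma$ let
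\[
H_j(t,x,y)=\sum_ke^{-t\lambda_{k,j}}\,\tg\varphi_{k,j}(x)\otimes\overline{\tg\varphi_{k,j}(y)}.
\]
The terms with $k>N$ cancel in $H_1-H_2$, so this difference is entire in $t$ and continuous in $(x,y)$. For $x\ne y$ it is $O(t^\infty)$ as $t\to0$, by the heat kernel estimate used in Proposition \ref{start}. It therefore vanishes for $x\ne y$, and then for all $x,y$, since $\dim\Gamma\ge1$.

For $\lambda\in\R$ let $E_j=\ker(P_j-\lambda)$, and let $R_j:E_j\to L^2(\Gamma;\C^m)$ be given by $\tg$, where $\Gamma$ carries a fixed smooth positive density of finite mass. Comparing the coefficients of $e^{-t\lambda}$, we get $R_1R_1^*=R_2R_2^*$. Hence there is a partial isometry $W_\lambda:E_2\to E_1$, vanishing on $\ker R_2$, such that $W_\lambda R_2^*=R_1^*$. It satisfies $R_1W_\lambda=R_2$ and $R_2W_\lambda^*=R_1$. Since $\tg$ is continuous on $\mathcal D(P_j)$, the direct sum $W=\bigoplus_\lambda W_\lambda$ has the properties \eqref{W}. Section 4 now gives Theorem \ref{incomplete}.

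\begin{thebibliography}{99}

\bibitem{AN} S. Agmon, L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967).

\bibitem{AB} N. Aroua, M. Bellassoued, \emph{Determination of first order perturbation for bi-harmonic operator by asymptotic boundary spectral data}, arXiv:2304.12614.

\bibitem{BK} M. Belishev, Y. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations \textbf{17} (1992).

\bibitem{Be} Yu. Berezanskii, \emph{The uniqueness theorem in the inverse problem of spectral analysis for the Schr\"odinger equation}, Trudy Moskov. Mat. Obshch. \textbf{7} (1958).

\bibitem{BG} S. Bhattacharyya, T. Ghosh, \emph{An inverse problem on determining second order symmetric tensor for perturbed biharmonic operator}, arXiv:2010.00192.

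\bibitem{Bo} G. Borg, \emph{Eine Umkehrung der Sturm-Liouvilleschen Eigenwertaufgabe}, Acta Math. \textbf{78} (1946).

\bibitem{GL} I. Gel'fand, B. Levitan, \emph{On the determination of a differential equation from its spectral function}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{15} (1951).

\bibitem{Gr} P. Greiner, \emph{An asymptotic expansion for the heat equation}, Arch. Rational Mech. Anal. \textbf{41} (1971).

\bibitem{H1} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{H2} L. H\"ormander, \emph{On the uniqueness of the Cauchy problem under partial analyticity assumptions}, in: Geometrical optics and related topics, Birkh\"auser, 1997.

\bibitem{Is} H. Isozaki, \emph{Some remarks on the multi-dimensional Borg-Levinson theorem}, J. Math. Kyoto Univ. \textbf{31} (1991).

\bibitem{KK} A. Katchalov, Y. Kurylev, \emph{Multidimensional inverse problem with incomplete boundary spectral data}, Comm. Partial Differential Equations \textbf{23} (1998).

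\bibitem{KKL} A. Katchalov, Y. Kurylev, M. Lassas, \emph{Inverse boundary spectral problems}, Chapman \& Hall/CRC, 2001.

\bibitem{KLU} K. Krupchyk, M. Lassas, G. Uhlmann, \emph{Inverse boundary value problems for the perturbed polyharmonic operator}, Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem{KP} K. Krupchyk, L. P\"aiv\"arinta, \emph{A Borg-Levinson theorem for higher order elliptic operators}, arXiv:1011.1995.

\bibitem{LL} C. Laurent, M. L\'eautaud, \emph{Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves}, arXiv:1506.04254.

\bibitem{Le} N. Levinson, \emph{The inverse Sturm-Liouville problem}, Mat. Tidsskr. B (1949).

\bibitem{LYZ} P. Li, X. Yao, Y. Zhao, \emph{Stability for the multi-dimensional Borg-Levinson theorem of the biharmonic operator}, arXiv:2109.01497.

\bibitem{MT} V. Matveev, M. Troyanov, \emph{The Binet-Legendre metric in Finsler geometry}, Geom. Topol. \textbf{16} (2012).

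\bibitem{NSU} A. Nachman, J. Sylvester, G. Uhlmann, \emph{An $n$-dimensional Borg-Levinson theorem}, Comm. Math. Phys. \textbf{115} (1988).

\bibitem{No} R. Novikov, \emph{A multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$}, Funct. Anal. Appl. \textbf{22} (1988).

\bibitem{OA} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 2026, github.com/openai/math.

\bibitem{Pl} A. Pli\'s, \emph{A smooth linear elliptic differential equation without any solution in a sphere}, Comm. Pure Appl. Math. \textbf{14} (1961).

\bibitem{Ro} L. Robbiano, \emph{Th\'eor\`eme d'unicit\'e adapt\'e au contr\^ole des solutions des probl\`emes hyperboliques}, Comm. Partial Differential Equations \textbf{16} (1991).

\bibitem{RZ} L. Robbiano, C. Zuily, \emph{Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients}, Invent. Math. \textbf{131} (1998).

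\bibitem{Ta} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995).

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
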